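\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linktocpage,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\GL}{\operatorname{GL}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\title{Finite determination and growth gaps for degree sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
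Urech proved that finitely generated monoids of dominant rational maps have only countably many degree sequences. We prove a Noetherian property that is stronger than countability. In a fixed dimension, any upper bound on a degree sequence can be tested on finitely many terms, uniformly in the field, the embedded variety and the number of generators. We also show that every degree sequence in dimension $d$ lies between constant multiples of $\lambda^n$ and $n^{2d-2}\lambda^n$ for some $\lambda\geq 1$. Hence no finitely generated monoid has intermediate degree growth, and for generators of bounded degree the rates $\lambda$ form a compact well-ordered set. Finally, an unbounded degree sequence of a finitely generated monoid on $\PP^d$, $d\geq3$, grows at least like $n^{1/(d-1)}$. All results hold in every characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

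\subsection{Degree sequences}
Let $X$ be a smooth, geometrically connected projective variety of dimension $d$ over a field $k$, and let $H$ be an ample divisor class. The degree of a dominant rational self-map $g$ of $X$ is $\deg(g)=g^*H\cdot H^{d-1}$. It does not change under field extension, so we always assume that $k$ is algebraically closed.

Let $S$ be a set of dominant rational self-maps of $X$ that contains the identity and on which the degree is bounded. We write $S^n$ for the set of compositions of $n$ elements of $S$, and we call
\[
D_S(n):=\max_{g\in S^n}\deg(g),\qquad n\in\Z^+,
\]
a \emph{degree sequence}. For finite $S$ this is the notion introduced by Urech \cite{Ure}. The \emph{growth rate} $\lambda(D):=\lim D(n)^{1/n}$ of a degree sequence $D$ always exists (Section~\ref{sec:nef}).

We denote by $\cD_d$ the set of all degree sequences with $\dim X=d$ and $H$ very ample, over all fields. Replacing $H$ by $mH$ multiplies every degree by $m^d$. So every degree sequence has an integer multiple in some $\cD_d$.

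\subsection{Finite determination of degree sequences}
Bonifant and Fornaess \cite{BF} showed that the iterates of rational self-maps of complex projective space produce only countably many sequences of degrees. Urech \cite[Theorem~1.1]{Ure} extended this to all finite sets $S$, by descending to finitely generated fields. Our first result strengthens his theorem.

\begin{theorem}\label{thm:finite}
For every $d$ and every function $\varphi\colon\Z^+\to\R$ there is an integer $n_0$ with the following property. If $D\in\cD_d$ satisfies $D(n)\leq\varphi(n)$ for all $n\leq n_0$, then $D(n)\leq\varphi(n)$ for all $n$.
\end{theorem}

For a fixed number of generators, a statement of this kind follows from Hilbert's basis theorem. Here $n_0$ does not depend on the number of generators, which may be infinite. The tool that gives this uniformity is Cohen's theorem on Noetherianity up to symmetry.

We order sequences term by term, and convergence of sequences means convergence of each term.

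\begin{corollary}\label{cor:count}\leavevmode
\begin{enumerate}
\item The set of all degree sequences is countable, also when infinite sets $S$ are allowed.
\item If $D_i\in\cD_d$ converge to $D$, then $D\in\cD_d$, and $D_i\leq D$ for all large $i$.
\item The set $\cD_d$ contains no infinite strictly decreasing chain.
\end{enumerate}
\end{corollary}

\subsection{Previous results on growth}
Lonjou, Przytycki and Urech \cite{LPU} proved that the degree sequence of a finitely generated subgroup of the plane Cremona group is bounded or grows linearly, quadratically or exponentially.

In higher dimension, Hu \cite{Hu} recently proved that the iterates of a single map satisfy $\deg(f^n)=O(n^{2d-2}\lambda^n)$, together with analogous bounds in every codimension. This excludes intermediate growth for one map and answers Questions~1 and~5 of \cite{Ure}. His proof uses that the intersection numbers of $(f^i)^*H$ and $(f^j)^*H$ depend, up to scaling, only on $j-i$. This is not available for several maps. Xie \cite{Xie} proved that the dynamical degrees of a single map are lower semicontinuous in families.

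As for lower bounds, Urech showed that an unbounded degree sequence grows at least like $n^{1/d}$ for polynomial endomorphisms of $\A^d$, and gave a bound of order $(\log n)^{1/d}$ for rational maps of $\PP^d$ over a finite field \cite{Ure}. For one birational map of $\PP^d$ over any field, Cantat and Xie \cite{CX} obtained a bound of inverse Ackermann type. Lonjou and Urech \cite{LU} obtained a linear bound for a map that is not conjugate to a pseudo-automorphism.

\subsection{Types of degree growth}
We prove that the upper bound known for one map holds for every degree sequence.

\begin{theorem}\label{thm:upper}
Let $D$ be a degree sequence in dimension $d$, with growth rate $\lambda$. There is a constant $C$ such that
\[
d^{-1}\lambda^n\leq D(n)\leq C\,n^{2d-2}\lambda^n\qquad\text{for all }n\geq1.
\]
In particular, either $D$ grows exponentially or $D(n)=O(n^{2d-2})$.
\end{theorem}

\begin{example}
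The exponent cannot be lowered, by a standard example. Let $E$ be an elliptic curve, $J\in\GL_d(\Z)$ a unipotent Jordan block and $m\geq1$. The endomorphism $f=mJ$ of $E^d$ satisfies $\deg(f^n)\asymp\|m^nJ^n\|^2\asymp n^{2d-2}m^{2n}$.
\end{example}

The proof of Theorem~\ref{thm:upper} also applies to limits of degree sequences. Combined with Theorem~\ref{thm:finite}, it gives the following.

\begin{corollary}\label{cor:rates}
Fix $d$ and $K$, and consider the sequences $D_S\in\cD_d$ with $D_S(1)\leq K$.
\begin{enumerate}
\item Their growth rates form a compact well-ordered subset of $\R$.
\item For every $\mu\geq1$ there are constants $C$ and $n_0$, depending only on $d$, $K$ and $\mu$, such that the following are equivalent:
\begin{enumerate}
\item $\lambda(D_S)\leq\mu$;
\item $D_S(n)\leq Cn^{2d-2}\mu^n$ for all $n\leq n_0$;
\item any $n_0$ elements of $S$, together with the identity, have growth rate at most $\mu$.
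\end{enumerate}
\end{enumerate}
\end{corollary}

For single maps, well-ordering results of this kind are due to Blanc and Cantat \cite{BC} and to Xie \cite{Xie}.

\subsection{Slowly growing degree sequences}
For dominant maps, the next theorem improves both of Urech's lower bounds for monoids. The maps need not be polynomial, the field is arbitrary, and the exponent is larger.

\begin{theorem}\label{thm:lower}
Let $d\geq3$ and let $S$ be a finite set of dominant rational self-maps of $\PP^d$ over any field. Then either $D_S$ is bounded, or there is $c>0$ such that $D_S(n)\geq c\,n^{1/(d-1)}$ for all $n$.
\end{theorem}

So the degree sequence of a finitely generated subgroup of a Cremona group of rank $d\geq 3$ is bounded, or lies between $cn^{1/(d-1)}$ and $Cn^{2d-2}$, or is exponential. This falls short of a classification as in the plane. We do not expect the exponent $1/(d-1)$ to be optimal, and we do not answer the following question.

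\begin{question}
Does every degree sequence with growth rate $1$ satisfy $D(n)\asymp n^\ell$ for an integer $\ell$?
\end{question}

\section{Preliminaries}

\subsection{Noetherianity up to symmetry}
We use the following theorem of Cohen \cite{Coh}; see \cite{Dra} for an exposition.

\begin{theorem}\label{thm:cohen}
Let $R$ be a Noetherian ring and $N\geq1$. Let the permutations of $\Z^+$ act on $R[x_{ij}\mid 1\leq i\leq N,\ j\in\Z^+]$ through the index $j$. Then every ascending chain of ideals that are stable under this action is stationary.
\end{theorem}

\subsection{Nef classes}\label{sec:nef}
By a \emph{class} on $X$ we mean a real numerical Cartier divisor class on a normal projective variety with a birational morphism to $X$. We identify a class with its pullbacks to higher models. We write $A\leq B$ if $B-A$ is pseudo-effective. An intersection product of nef classes is monotone in each factor, and it is positive if all factors are big.

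A dominant rational map $g$ acts on classes by pullback, and $(g\circ h)^*=h^*g^*$. This action preserves nefness, bigness and the order, and it multiplies all intersection numbers by $[k(X):g^*k(X)]$. We refer to \cite{Dang} for these facts.

Siu's inequality holds in every characteristic \cite{Cut}. It says that if $A$ is nef and $B$ is nef and big, then
\begin{equation}\label{eq:siu}
A\leq d\,\frac{A\cdot B^{d-1}}{B^d}\,B.
\end{equation}
In particular $g^*H\leq d\deg(g)H/H^d$. So the sequence $dD_S(n)/H^d$ is submultiplicative. Hence $\lambda=\lambda(D_S)$ exists, and
\begin{equation}\label{eq:fekete}
d^{-1}\lambda^n\leq D_S(n)\leq(dD_S(1))^n.
\end{equation}

The next inequality was brought into the study of degree growth by Hu and Jiang; see \cite[Section~2]{Hu}. We recall its short proof from there.

\begin{lemma}[Ptolemy inequality]\label{lem:ptolemy}
Let $\Omega$ be a product of $d-2$ nef classes and put $(xy):=x\cdot y\cdot\Omega$. For nef classes $x,y,z,w$ we have
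\[
\sqrt{(xz)(yw)}\leq\sqrt{(xw)(yz)}+\sqrt{(xy)(zw)}.
\]
\end{lemma}

\begin{proof}
By the Hodge index theorem, the Gram matrix of $x,y,z,w$ has at most one positive eigenvalue. This remains true if its nonnegative diagonal is replaced by zeros. The new matrix has trace zero, so its determinant is at most zero. If $a,b,c$ are the three square roots in the statement, this determinant equals $-(a+b+c)(-a+b+c)(a-b+c)(a+b-c)$. It would be positive if $a>b+c$.
\end{proof}

The following lemma provides a substitute for the almost extremal norms that Rota and Strang \cite{RS} attach to a set of matrices.

\begin{lemma}\label{lem:extremal}
Put $c_d:=2d^{d+1}$. For every $\mu>\lambda(D_S)$ there is a nef and big class $B$ such that $g^*B\leq c_d\,\mu^nB$ for all $n\geq0$ and all $g\in S^n$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the set of classes $\mu^{-n}g^*H$ with $n\geq0$ and $g\in S^n$. By \eqref{eq:siu}, they are all bounded by one multiple of $H$. So the supremum $M$ of the products $A_1\cdots A_d$ with $A_i\in\mathcal A$ is finite and positive. Choose $A_1,\dots,A_d\in\mathcal A$ whose product is at least $M/2$, and put $B:=A_1+\dots+A_d$.

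Then $B^d\geq M/2$, and $A\cdot B^{d-1}\leq d^{d-1}M$ for every $A\in\mathcal A$. So $A\leq2d^dB$ by \eqref{eq:siu}. If $g\in S^n$, then $\mu^{-n}g^*B$ is a sum of $d$ elements of $\mathcal A$.
\end{proof}

\subsection{Relative degrees}
Let $A$ and $B$ be nef and big classes, and let $E$ be nef. We define
\[
\delta_p(E,A):=\frac{E\cdot B^p\cdot A^{d-1-p}}{B^p\cdot A^{d-p}},\qquad
\beta_p(B,A):=\frac{B^p\cdot A^{d-p}}{B^{p-1}\cdot A^{d-p+1}},
\]
for $0\leq p\leq d-1$ and $1\leq p\leq d$ respectively. The class $B$ is left out of the notation $\delta_p$. The function $\delta_p(\,\cdot\,,A)$ is linear and monotone. It satisfies $\delta_p(A,A)=1$ and $\delta_p(B,A)=\beta_{p+1}(B,A)$.

\begin{lemma}\label{lem:rel}
Let $1\leq p\leq d-1$.
\begin{enumerate}
\item $\beta_p(B,A)\geq\beta_{p+1}(B,A)$.
\item If $B'\leq B$ is nef and big, then $\beta_p(B',A)\leq d\,\beta_p(B,A)$.
\item $\delta_{p-1}(E,A)\leq4\,\delta_p(E,A)\,\beta_p(B,A)/\beta_{p+1}(B,A)$.
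\item If $A'$ is nef and $\kappa^{-1}A\leq A'\leq\kappa A$, then
\[
\sqrt{\frac{\delta_{p-1}(E,A)}{\beta_p(B,A)}}\leq
\sqrt{\frac{\delta_{p-1}(E,A')}{\beta_p(B,A')}}
+d\kappa^{2d}\sqrt{\frac{\delta_p(E,A)}{\beta_p(B,A)}}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) is the Khovanskii--Teissier inequality.

(2) For any product $\Omega$ of $d-p$ nef classes we have
\[
(B'^p\cdot\Omega)(A\cdot B^{p-1}\cdot\Omega)\leq p\,(A\cdot B'^{p-1}\cdot\Omega)(B'\cdot B^{p-1}\cdot\Omega).
\]
Indeed, by continuity and homogeneity we may assume that all classes are ample on one model and that $\Omega$ is the class of an irreducible complete intersection. The inequality then follows from \eqref{eq:siu} on this variety of dimension $p$. Now take $\Omega=A^{d-p}$ and use $B'\leq B$ in the last factor.

(3) Apply Lemma~\ref{lem:ptolemy} to $(x,y,z,w)=(E,B,A,B)$ and $\Omega=B^{p-1}\cdot A^{d-1-p}$. This gives $(EA)(BB)\leq4(EB)(AB)$, which is the assertion.

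(4) Put $e:=d-p$ and
\[
u_j:=\frac{E\cdot B^{p-1}\cdot A^{e-j}\cdot A'^j}{B^p\cdot A^{e-j}\cdot A'^j},\qquad0\leq j\leq e.
\]
The first two square roots in the assertion are $\sqrt{u_0}$ and $\sqrt{u_e}$. For $j<e$ take $\Omega=B^{p-1}\cdot A^{e-1-j}\cdot A'^j$. Then $u_j=(EA)/(BA)$ and $u_{j+1}=(EA')/(BA')$. Lemma~\ref{lem:ptolemy} gives
\[
\sqrt{u_j}\leq\sqrt{u_{j+1}}+\sqrt{\frac{(EB)(AA')}{(BA)(BA')}}.
\]
Replace $A'$ by $A$ everywhere in the last fraction, including in $\Omega$. This changes the fraction by a factor of at most $\kappa^{4d}$, and turns it into $\delta_p(E,A)/\beta_p(B,A)$. It remains to sum over $j$.
\end{proof}

\section{Proofs}

\subsection{Proof of Theorem \ref{thm:finite}}\label{sec:finite}
We may assume that $\varphi$ takes integer values. Put $K:=\varphi(1)$ and $r:=2d+1$. We only have to consider data $(X,H,S)$ with $D_S(1)\leq K$. Since $S$ contains the identity, $H^d\leq K$. After a general projection, $X$ is a smooth subvariety of $\PP^r$ of degree at most $K$.

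Such subvarieties, over all fields, form a bounded family \cite{Kle}. So they occur as geometric fibres of finitely many smooth closed families $\mathcal X\subset\PP^r_T$, where $T=\operatorname{Spec}R$ is connected and of finite type over $\Z$. It suffices to treat one such family. The number $H^d$ is constant on it. Fix $e\geq K$ so large that on every fibre $X$, every section of $\cO_X(e)$ is the restriction of a form of degree $e$.

\smallskip
\emph{Formulas for the maps.}
A map $s\in S$ is given by $r+1$ sections of $\cO_X(E)$, where $E$ is an effective divisor of degree at most $K$. A subvariety of $\PP^r$ of degree $a$ is cut out set-theoretically by forms of degree $a$. Applying this to the components of $E$, we see that $eH-E$ is linearly equivalent to an effective divisor. Hence $s$ is given by $r+1$ forms of degree $e$. Their coefficients define a point $P(s)\in\A^N(k)$, where $N$ depends only on $r$ and $e$. We choose one such point for each $s$.

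\smallskip
\emph{Closed conditions.}
Given a point $(t,P_1,\dots,P_n)$ of $T\times(\A^N)^n$, let $Q_0,\dots,Q_r$ be the forms of degree $e^n$ of the composition $P_1\circ\dots\circ P_n$. Let $Z_{n,m}$ be the set of points at which the $Q_i$ vanish along a common effective divisor of the geometric fibre over $t$, whose degree lies between $e^nH^d-m$ and $e^nH^d$.

Since $\mathcal X\to T$ is smooth, the effective divisors of bounded degree on its fibres are parametrized by a projective $T$-scheme. The vanishing of the $Q_i$ along such a divisor is a closed condition. So $Z_{n,m}$ is closed.

If $P_j=P(s_j)$ with $s_j$ dominant, then the $Q_i$ are not all zero on $X$, and they define $s_1\circ\dots\circ s_n$. The degree of this map is $e^nH^d$ minus the degree of the largest common divisor of the $Q_i$. Therefore
\begin{equation}\label{eq:closed}
\deg(s_1\circ\dots\circ s_n)\leq m\iff(t,P(s_1),\dots,P(s_n))\in Z_{n,m}.
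\end{equation}

\smallskip
\emph{The chain of ideals.}
In the ring $R[x_{ij}]$ of Theorem~\ref{thm:cohen}, regard $x_{1j},\dots,x_{Nj}$ as the coordinates of $P_j$. Let $I_n$ be the smallest permutation-stable ideal that contains the ideals of $Z_{j,\varphi(j)}$ for all $j\leq n$. By Theorem~\ref{thm:cohen}, there is $n_0$ such that $I_n=I_{n_0}$ for all $n\geq n_0$.

Suppose that $X$ is the fibre over $t\in T(k)$ and that $D_S(j)\leq\varphi(j)$ for $j\leq n_0$. Let $s_1,s_2,\dots$ be any sequence in $S$. The points $t,P(s_1),P(s_2),\dots$ define a ring homomorphism $R[x_{ij}]\to k$. By \eqref{eq:closed}, applied to all permutations of the sequence, it vanishes on $I_{n_0}$. So it vanishes on every $I_n$. By \eqref{eq:closed} again, $\deg(s_1\circ\dots\circ s_n)\leq\varphi(n)$ for all $n$. \qed

\subsection{Proof of Corollary \ref{cor:count}}
(1) For $D\in\cD_d$, let $n_0(D)$ be given by Theorem~\ref{thm:finite} with $\varphi=D$. Attach to $D$ the finite string $(D(1),\dots,D(n_0(D)))$. If $D$ and $D'$ have the same string, then $D\leq D'\leq D$. So $\cD_d$ is countable, and (1) follows.

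(2) Theorem~\ref{thm:finite} with $\varphi=D$ gives $D_i\leq D$ for large $i$. After passing to a subsequence, $D_i(1)$ is constant and the $D_i$ come from points $t_i\in T(k_i)$ and sets $P(S_i)\subset\A^N(k_i)$ of one family as in Section~\ref{sec:finite}.

Take a nonprincipal ultraproduct of the fields $k_i$, the points $t_i$ and the sets $P(S_i)$. By Chevalley's theorem, defining a dominant self-map of the fibre is a constructible condition on $T\times\A^N$. So by \L o\'s's theorem and \eqref{eq:closed}, the ultraproduct is a set of dominant maps whose degree sequence is $D$.

(3) A decreasing chain $D_1\geq D_2\geq\cdots$ converges to some $D\leq D_i$. By (2), $D_i=D$ for large $i$. \qed

\subsection{Proof of Theorem \ref{thm:upper}}
The lower bound is \eqref{eq:fekete}. The upper bound is the case $D_i=D$ of the following proposition.

\begin{proposition}\label{prop:limit}
Let $D_i$ be degree sequences in dimension $d$ that converge to a sequence $D$, and suppose that $\lambda(D_i)\to\mu$. Then $D(n)\leq Cn^{2d-2}\mu^n$ for some constant $C$ and all $n\geq 1$.
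\end{proposition}

The model for the proof is the classical argument for a set of matrices. There one puts the matrices in block triangular form and loses a factor $n$ for each additional block. Here the limits of the functions $\delta_p$ replace the restrictions to invariant subspaces, and each step costs a factor $n^2$.

\begin{proof}
Let $D_i$ come from $(X_i,H_i,S_i)$. Choose $\mu_i>\lambda(D_i)$ with $\mu_i\to\mu$, and let $B_i$ be given by Lemma~\ref{lem:extremal}. We drop the index $i$ from $H$, $S$ and $B$. All limits are taken as $i\to\infty$ with $n$ fixed.

We may assume that $D_i(1)=K$ for all $i$. For $s\in S$, inequality \eqref{eq:siu} gives $s^*H\leq dKH$. Since $(s^*H)^d\geq H^d$, it then gives $H\leq d(dK)^{d-1}s^*H$. So with $\kappa:=d(dK)^d$ we have
\begin{equation}\label{eq:kappa}
\kappa^{-1}H\leq s^*H\leq\kappa H\qquad\text{for all }s\in S.
\end{equation}

Put $\beta_p:=\beta_p(B,H)$. After passing to a subsequence, each ratio $\beta_p/\beta_{p+1}$ converges in $[1,\infty]$. Define
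\[
M_p(n):=\limsup_{i\to\infty}\ \max_{0\leq m\leq n}\ \sup_{g\in S^m}\mu_i^{-m}\,\delta_p(g^*H,H).
\]
Then $1\leq M_p(n)\leq\kappa^n$ and $D(n)\leq KM_0(n)\mu^n$.

By \eqref{eq:siu} and Lemma~\ref{lem:extremal}, every $g\in S^m$ satisfies
\[
g^*H\leq d\,\frac{H\cdot B^{d-1}}{B^d}\,g^*B\leq dc_d\,\mu_i^m\,\frac{H\cdot B^{d-1}}{B^d}\,B.
\]
Intersecting with $B^{d-1}$ gives $M_{d-1}(n)\leq dc_d$. It therefore suffices to find, for each $1\leq p\leq d-1$, a constant $C$ such that
\begin{equation}\label{eq:step}
M_{p-1}(n)\leq C(n+1)^2M_p(n)\qquad\text{for all }n.
\end{equation}
If $\beta_p/\beta_{p+1}$ has a finite limit, this follows from Lemma~\ref{lem:rel}(3). So assume that $\beta_p/\beta_{p+1}\to\infty$.

\smallskip
\emph{An intermediate class.}
Put $t:=\sqrt{\beta_p\beta_{p+1}}$, $A:=H+B/t$ and $z_j:=t^{-j}B^j\cdot H^{d-j}$. By Lemma~\ref{lem:rel}(1), the ratio $z_j/z_{j-1}=\beta_j/t$ tends to $\infty$ for $j\leq p$ and to $0$ for $j>p$. So $z_j=o(z_p)$ for $j\neq p$. For $h\in S^n$ we have
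\[
A^d\geq\binom dpz_p,\qquad
h^*H\cdot A^{d-1}=\sum_{j=0}^{d-1}\binom{d-1}jz_j\,\delta_j(h^*H,H),
\]
and $\delta_j(h^*H,H)\leq\kappa^n$. So \eqref{eq:siu} gives, uniformly in $h\in S^n$,
\begin{equation}\label{eq:inter}
h^*H\leq\bigl(d\,\delta_p(h^*H,H)+o(1)\bigr)(H+B/t).
\end{equation}

\smallskip
\emph{Estimates along a word.}
Let $g=s_m\circ\dots\circ s_1$ with $s_j\in S$ and $m\leq n$. For $0\leq j\leq m$ put
\[
g_j:=s_j\circ\dots\circ s_1,\qquad h_j:=s_m\circ\dots\circ s_{j+1},\qquad A_j:=g_j^*H.
\]
Then $A_0=H$ and $A_m=g^*H=g_j^*h_j^*H$. By \eqref{eq:kappa}, $\kappa^{-1}A_j\leq A_{j+1}\leq\kappa A_j$.

By Lemmas~\ref{lem:extremal} and~\ref{lem:rel}(2),
\begin{equation}\label{eq:beta}
\beta_p=\beta_p(g_j^*B,A_j)\leq dc_d\,\mu_i^j\,\beta_p(B,A_j).
\end{equation}
Next, apply $g_j^*$ to \eqref{eq:inter} with $h=h_j$. This gives
\[
A_m\leq\bigl(d\,\mu_i^{m-j}M_p(n)+o(1)\bigr)\bigl(A_j+c_d\,\mu_i^jB/t\bigr).
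\]
We have $\delta_p(B,A_j)=\beta_{p+1}(B,A_j)\leq\kappa^{2dn}\beta_{p+1}=o(t)$. Hence
\begin{equation}\label{eq:delta}
\delta_p(A_m,A_j)\leq d\,\mu_i^{m-j}M_p(n)+o(1).
\end{equation}

\smallskip
\emph{Summation.}
Apply Lemma~\ref{lem:rel}(4) with $E=A_m$ to the pairs $(A_j,A_{j+1})$ and add the resulting inequalities. Since $\delta_{p-1}(A_m,A_m)=\delta_p(A_m,A_m)=1$, we obtain
\[
\sqrt{\delta_{p-1}(g^*H,H)}\leq d\kappa^{2d}\sum_{j=0}^m
\sqrt{\frac{\beta_p}{\beta_p(B,A_j)}\,\delta_p(A_m,A_j)}.
\]
By \eqref{eq:beta} and \eqref{eq:delta}, each expression under a square root on the right is at most $d^2c_d\,\mu_i^mM_p(n)+o(1)$, uniformly in $g$. This proves \eqref{eq:step} with $C=d^4c_d\kappa^{4d}$.
\end{proof}

\subsection{Proof of Corollary \ref{cor:rates}}
By \eqref{eq:fekete} and Corollary~\ref{cor:count}(2), the set of $D\in\cD_d$ with $D(1)\leq K$ is compact.

(1) Suppose that $D_i\to D$ in this set. Then $D_i\leq D$, and hence $\lambda(D_i)\leq\lambda(D)$, for large $i$. On the other hand, Proposition~\ref{prop:limit} gives $\lambda(D)\leq\liminf\lambda(D_i)$. So $\lambda$ is continuous, and its image is compact. The same two inequalities show that $\lambda(D_i)$ cannot be strictly decreasing. Since every sequence has a convergent subsequence, the image is well ordered.

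(2) We claim that there is one constant $C$ such that $\lambda(D)\leq\mu$ implies $D(n)\leq Cn^{2d-2}\mu^n$ for all $n$. Otherwise, there is a convergent sequence $D_i\to D$ with $\lambda(D_i)\leq\mu$ for which the best constants tend to infinity. By continuity $\lambda(D)\leq\mu$. Since $D_i\leq D$ for large $i$, this contradicts Theorem~\ref{thm:upper} for $D$.

Let $n_0$ be given by Theorem~\ref{thm:finite} for $\varphi(n)=Cn^{2d-2}\mu^n$. Then (b) implies (a), and (a) clearly implies (c). A word of length at most $n_0$ involves at most $n_0$ elements of $S$. So (c) implies (b) by the claim. \qed

\subsection{Proof of Theorem \ref{thm:lower}}
Write $D=D_S$ and $\Delta=\bigcup_nS^n$. We assume that
\begin{equation}\label{eq:slow}
\inf_n D(n)/n^{1/(d-1)}=0,
\end{equation}
and we show that $D$ is bounded. As $d\geq3$, this assumption excludes any lower bound of the form $D(n)\geq c\sqrt n$. The topological degree of $s^n$ is at most $D(n)^d$, so every $s\in S$ is birational. Let $G$ be the group generated by $S$. Implied constants below are independent of $g\in\Delta$ and of $n$.

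Step~1 uses the action on hypersurfaces studied in \cite{CC,LU}; see \cite{Cor} for commensurated subsets in general. Step~3 adapts the linear independence argument of \cite{Ure}.

Let $\cV$ be the set of divisorial valuations of $k(\PP^d)=k(x_1,\dots,x_d)$ with value group $\Z$. The group $G$ acts on $\cV$ by $(gv)(a)=v(a\circ g)$. Let $P\subset\cV$ be the set of irreducible hypersurfaces of $\PP^d$. For a nonzero rational function $a$, let $\deg(a)$ be the degree of its polar divisor. For each $v\in\cV$ there is a constant $C_v$ such that
\begin{equation}\label{eq:izumi}
|v(a)|\leq C_v\deg(a).
\end{equation}
To see this, pull back the zero and polar divisors of $a$ to a projective model on which $v$ is a divisor, and intersect them with a power of an ample class.

\smallskip
\emph{Step 1. There is a $G$-stable set $P'\subset\cV$ that differs from $P$ by a finite set.}

The ramification divisor of a birational map $g$ has degree $(d+1)(\deg(g)-1)$. This bounds the number of hypersurfaces contracted by $g$. The inverse $g^{-1}$ contracts the same number, as one sees by computing the rank of the class group of the normalized graph through both projections. Fix $n$ and put $m:=2(d+1)D(n)$. Then $|gP\mathbin\triangle P|\leq m$ for $g\in S^n$.

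The group $G$ acts by isometries on the affine Hilbert space $1_P+\ell^2(\cV)$. Let $y_j$ and $\rho_j$ be the circumcentre and circumradius of $O_j:=\{1_{gP}\mid g\in S^j\}$. We have $\rho_n^2\leq m$. So $\rho_{j+1}^2-\rho_j^2\leq m/n$ for some $j<n$.

For every point $z$ one has $\max_{x\in O_j}\|x-z\|^2\geq\rho_j^2+\|z-y_j\|^2$. Since $O_j\cup sO_j\subset O_{j+1}$, both $y_j$ and $sy_j$ lie within $\sqrt{m/n}$ of $y_{j+1}$. So $y:=y_j$ satisfies
\[
\|sy-y\|\leq2\sqrt{m/n}\quad\text{for all }s\in S,\qquad\|y-1_P\|^2\leq m.
\]
In particular, the set $Q$ of those $v$ with $y(v)\in[1/4,3/4]$ has at most $16m$ elements.

By \eqref{eq:slow} we can choose $n$ such that $m<\sqrt n/(24|S|)$ and $2\sqrt{m/n}\leq1/12$. For $\tau\in[1/3,2/3]$, the set $\{y>\tau\}$ differs from $P$ by a finite set. Suppose that none of these sets is $G$-stable. Then the closed intervals with endpoints $y(v)$ and $y(s^{-1}v)$, for $v\in Q$ and $s\in S$, cover $[1/3,2/3]$. By the Cauchy--Schwarz inequality, their total length is at most $|S|\sqrt{16m}\cdot2\sqrt{m/n}<1/3$. This is a contradiction.

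\smallskip
\emph{Step 2. An invariant divisor class.}

Let $Y\to\PP^d$ be a birational morphism from a normal projective variety on which all elements of $P'$ are divisors. Let $\partial$ be the finite set of prime divisors of $Y$ that are not in $P'$. Let $U$ be the group of nonzero rational functions $u$ with $v(u)=0$ for all $v\in P'$. Let $\Cl(P')$ be the free abelian group on $P'$ modulo principal divisors. We have an exact sequence of finitely generated abelian groups
\begin{equation}\label{eq:exact}
0\to U/k^*\to\Z^\partial\to\Cl(Y)\to\Cl(P')\to0.
\end{equation}
The group $G$ acts by pullback on the two outer groups.

Put $\eta(v):=\max(0,-v(x_1),\dots,-v(x_d))$. This is the coefficient at $v$ of the hyperplane at infinity. Write $g=[f_0:\dots:f_d]$ with coprime polynomials $f_i\in k[x_1,\dots,x_d]$. Then $\eta(gv)-v(f_0)=-\min_iv(f_i)$. This number is zero for the hypersurfaces of $\A^d$. By \eqref{eq:izumi}, it is $O(\deg g)$ for the finitely many other prime divisors of $Y$. So the divisor $\sum_v\eta(gv)v$ on $Y$ has a class of norm $O(\deg g)$ in the lattice $\Cl(Y)$. Its image in $\Cl(P')$ is $g^*H$. Likewise, for fixed $u\in U$, the class of $u\circ g$ in $U/k^*$ has norm $O(\deg g)$.

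The powers of an element of infinite order in $\GL_r(\Z)$ grow at least linearly, by Kronecker's theorem. A submonoid of $\GL_r(\Z)$ whose elements have finite order is a finite group, by Minkowski's theorem. So by \eqref{eq:slow}, $\Delta$ acts through a finite group on $U/k^*$, and also on the span of the orbit of $H$ in $\Cl(P')\otimes\mathbb Q$. Hence the orbit of $H$ in $\Cl(P')$ is a finite set $\{g_1^*H,\dots,g_q^*H\}$, where $g_1=\mathrm{id}$.

Put $L(v):=\sum_i\eta(g_iv)$. Then $L\geq\eta\geq0$, and the class of $L$ in $\Cl(P')$ is invariant. So for each $g\in\Delta$ there is a rational function $c_g$, unique up to $U$, such that
\[
e_g(v):=L(gv)-L(v)-v(c_g)
\]
vanishes for all $v\in P'$. The element $(e_g(v))_{v\in\partial}$ of $\Z^\partial$ has an image of norm $O(\deg g)$ in $\Cl(Y)$. By \eqref{eq:exact}, we can choose $c_g$ so that $e_g(v)=O(\deg g)$ for $v\in\partial$. As $-v(c_g)\leq L(v)+e_g(v)$, we then have $\deg(c_g)=O(\deg g)$. We take $c_{\mathrm{id}}=1$.

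Define $T_g(a):=c_g\cdot(a\circ g)$. Then $T_hT_g$ and $T_{g\circ h}$ differ by a factor in $U$, and
\begin{equation}\label{eq:equiv}
v(T_ga)+L(v)+e_g(v)=(gv)(a)+L(gv).
\end{equation}
Let $F:=k(U)$. This field is $G$-stable, and each $T_g$ is semilinear over $F$.

\smallskip
\emph{Step 3. There is a finite-dimensional $F$-vector space $W$ of rational functions that contains $1,x_1,\dots,x_d$ and is stable under all $T_g$.}

Let $V$ be the $k$-span of $1,x_1,\dots,x_d$. Let $W_n$ be the $F$-span of the spaces $T_gV$ with $g\in S^n$. Then $W_{n+1}=\sum_{s\in S}T_sW_n$. If $W_{n+1}=W_n$ for some $n$, we are done. Otherwise $\dim_FW_n\geq n$ for all $n$. To contradict \eqref{eq:slow}, it then suffices to prove that
\begin{equation}\label{eq:dim}
\dim_FW_n=O\bigl(D(2n)^{d-1}\bigr).
\end{equation}

For $a\in V$, the right side of \eqref{eq:equiv} is nonnegative. So there is a fixed effective divisor $E$ on $\PP^d$ such that
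\begin{equation}\label{eq:poles}
T_gV\subset H^0(\PP^d,D(n)E)\qquad\text{for all }g\in S^n.
\end{equation}

Suppose first that $F\neq k$. Choose $u\in U\setminus k$ and enlarge $E$ by the polar divisor of $u$. Choose an $F$-basis of $W_n$ inside the union of the $T_gV$. Its products with $1,u,\dots,u^{D(n)}$ are linearly independent over $k$, and they lie in $H^0(\PP^d,2D(n)E)$. This space has dimension $O(D(n)^d)$, which gives \eqref{eq:dim}.

Suppose now that $F=k$. The linear system $W_n$ maps $\PP^d$ birationally onto a nondegenerate projective variety. Let $A$ be the pullback of its hyperplane class, in the sense of Section~\ref{sec:nef}. Then $A$ is nef and big, and $\dim W_n\leq A^d+d$. For $g\in S^n$, the class $g^*A$ is defined in the same way by $T_gW_n\subset W_{2n}$. So \eqref{eq:poles} gives
\[
A\cdot H^{d-1}=O(D(n)),\qquad g^*A\cdot H^{d-1}=O(D(2n)).
\]
By \eqref{eq:siu}, we have $H\cdot A^{d-1}=O(D(n)^{d-1})$ and $(A^d)H\leq d(H\cdot A^{d-1})A$. Pull the last inequality back by an element $g\in S^n$ of degree $D(n)$, and intersect with $H^{d-1}$. This gives $A^d=O(D(n)^{d-2}D(2n))$, which proves \eqref{eq:dim}.

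\smallskip
We have $g=[T_g1:T_gx_1:\dots:T_gx_d]$. If $F=k$, these coordinates lie in a fixed finite-dimensional $k$-vector space, so $D$ is bounded. From now on we assume that $F\neq k$. Put $N:=\dim_FW$. Each $T_g$ is bijective on $W$.

\smallskip
\emph{Step 4. Lattices in $W$.}

Choose $1,u_1,\dots,u_r\in U$ whose classes form a $G$-stable generating set of $U/k^*$. Let $Z$ be the normalization of the closure of the image of $[1:u_1:\dots:u_r]$. Then $k(Z)=F$, and $G$ acts on $Z$ by automorphisms that preserve the ample class $\cO_Z(1)$. So $G$ permutes the prime divisors $w$ of $Z$ and preserves their degrees $\deg w$.

Replace $Y$ by a higher model so that $\pi\colon Y\to Z$ is a morphism. We keep the functions $c_g$. For a prime divisor $w$ of $Z$ put
\[
\Lambda'_w:=\{a\in W\mid v(a)+L(v)\geq0\text{ for all prime divisors $v$ of $Y$ with }\pi(v)=w\}.
\]
These modules are stalks of the coherent sheaf $W\cap\pi_*\cO_Y(L+E')$, where $E'$ is a horizontal effective divisor that bounds the horizontal poles of $W$. So $\Lambda'_w$ is an $\cO_{Z,w}$-lattice in $W$. Fix a basis of $W$. For all but finitely many $w$, this basis generates $\Lambda'_w$.

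Define $\Lambda_w$ in the same way, using only the divisors $v\in P'$. Then $\Lambda_w=\Lambda'_w$ for all but finitely many $w$, and $T_g\Lambda_{gw}=\Lambda_w$ by \eqref{eq:equiv}. So the set $\Sigma$ of those $w$ for which $\Lambda_w$ is not a lattice is finite and $G$-stable. For $w\in\Sigma$ we redefine $\Lambda_w:=\Lambda'_w$.

Let $\nu_w\colon W\setminus\{0\}\to\Z$ be the order of vanishing with respect to $\Lambda_w$. Put
\[
\alpha_w(g):=\max_{a\neq0}\bigl(\nu_{gw}(a)-\nu_w(T_ga)\bigr),\qquad
\gamma_w(g):=\frac1N\,[T_g\Lambda_{gw}:\Lambda_w].
\]
Here $[\Lambda_1:\Lambda_2]$ is the length of $\Lambda_1/(\Lambda_1\cap\Lambda_2)$ minus the length of $\Lambda_2/(\Lambda_1\cap\Lambda_2)$. These numbers have the following properties.
\begin{itemize}
\item We have $\gamma_w(g)\leq\alpha_w(g)$, and both vanish for $w\notin\Sigma$.
\item We have $\sum_w\deg(w)\gamma_w(g)=0$. Indeed, let $l_w$ be the index of $\Lambda_w$ relative to the lattice generated by the fixed basis, and let $M_g$ be the matrix of $T_g$. Then $N\gamma_w(g)=l_{gw}-l_w-w(\det M_g)$.
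\item For $w\in\Sigma$ we have $\alpha_w(g)\leq C\deg(g)$. Indeed, fix bases of the finitely many lattices $\Lambda_w$ with $w\in\Sigma$. The images of these functions under $T_g$ have degree $O(\deg g)$, and \eqref{eq:izumi} applies.
\end{itemize}
It follows that $0\leq\alpha_w(g)-\gamma_w(g)\leq C\deg(g)$, after enlarging $C$.

\smallskip
\emph{Step 5. Conclusion.}

For $w\in\Sigma$ define
\[
\nu_w^{(n)}(a):=\min_{g\in S^n}\bigl(\nu_{g^{-1}w}(T_ga)+\gamma_{g^{-1}w}(g)\bigr).
\]
The expression in parentheses does not change if $T_g$ is multiplied by an element of $F^*$. Together with the additivity of the index, this gives the recursion
\[
\nu_w^{(n+1)}(a)=\min_{s\in S}\bigl(\nu^{(n)}_{s^{-1}w}(T_sa)+\gamma_{s^{-1}w}(s)\bigr).
\]
By Step~4, $\nu_w-CD(n)\leq\nu_w^{(n)}\leq\nu_w$.

The function $\nu_w^{(n)}$ takes values in $\frac1N\Z$, and $\nu_w^{(n)}(ta)=w(t)+\nu_w^{(n)}(a)$ for $t\in F^*$. So it is determined by the $N$ lattices $\{\nu_w^{(n)}\geq j/N\}$ with $0\leq j<N$. These lattices decrease with $n$, and they have colength $O(D(n))$ in $\Lambda_w$. If one of them decreased strictly at every step, we would get $n=O(D(n))$, contrary to \eqref{eq:slow}.

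Hence there is an $n$ with $\nu_w^{(n+1)}=\nu_w^{(n)}$ for all $w\in\Sigma$. By the recursion, the functions are stationary from then on. This means that $\alpha_w(g)-\gamma_w(g)$ is bounded on $\Delta$. So $\sum_w\deg(w)\alpha_w(g)$ is bounded on $\Delta$.

Now write $(T_g1,T_gx_1,\dots,T_gx_d)$ in the fixed basis, as a vector $(t_j)\in F^{N(d+1)}$. There is a finitely supported family of integers $b_w\geq0$, independent of $g$, such that
\[
-\min_jw(t_j)\leq\alpha_w(g)+b_w+b_{gw}.
\]
So the height $-\sum_w\deg(w)\min_jw(t_j)$ is bounded. An effective divisor of bounded degree on $Z$ is contained in a member of $|\cO_Z(m)|$ for a fixed $m$. Therefore, after multiplication by a common factor, the $t_j$ lie in a fixed finite-dimensional $k$-subspace of $F$. Then the coordinates of $g$ lie in a fixed finite-dimensional $k$-vector space of rational functions. So $D$ is bounded. \qed

\section{Remarks}

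\subsection{The dimension must be fixed}
The map $f(x_1,\dots,x_d)=(x_2,\dots,x_d,x_1^2)$ of $\PP^d$ satisfies $\deg(f^n)=2^{\lceil n/d\rceil}$. As $d$ grows, these sequences decrease strictly to the constant sequence $2$, and their growth rates $2^{1/d}$ decrease strictly to $1$. So Theorem~\ref{thm:finite}, Corollary~\ref{cor:count}(3) and Corollary~\ref{cor:rates}(1) fail if $d$ is allowed to vary.

\subsection{Boundedness is not detected by finite subsets}
Let $S$ consist of the identity and the maps $(x,y)\mapsto(x,y+1/(x-c))$ of $\PP^2$, for all $c\in k$. Every finite subset of $S$ has a bounded degree sequence, but $D_S(n)\asymp n$. In contrast, Corollary~\ref{cor:rates}(2) with $\mu=1$ shows that polynomial growth is detected by subsets of bounded size.

\end{document}
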